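\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\bs}{\backslash}
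\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tate}{Tate}

\title{The integral Tate conjecture for Hilbert modular varieties at base change ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hecke translates of a Hirzebruch--Zagier cycle span a saturated sublattice of the middle $p$-adic cohomology of the Hilbert modular variety of a totally real quadratic extension $E/F$, localized at a minimally ramified base change ideal with large Galois image. When this ideal is generic over $F$, we deduce the integral Tate conjecture in codimension $[F:\Q]$ for the localized cohomology. We also prove it for the fourfolds attached to biquadratic fields, at ideals coming from $\Q$. These are integral refinements of results of Harder--Langlands--Rapoport, Ramakrishnan and Getz--Hahn. The proof goes through an exact formula for a twisted adjoint $L$-value in terms of congruence numbers.
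\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem about a Shimura variety is to decide which cohomology classes are accounted for by its Shimura subvarieties. For Hilbert modular surfaces, Harder, Langlands and Rapoport \cite{HLR86} used the twisted curves of Hirzebruch and Zagier \cite{HZ76} to prove the Tate conjecture outside the CM part, which was then treated in \cite{Kl87,MR87}. Ramakrishnan \cite{Ra04} obtained results in codimension two on fourfolds, and Getz and Hahn \cite{GH14} in higher dimension. All these results have rational coefficients.

In this paper we study the same problem with $p$-integral coefficients. We show, under explicit conditions on a residual Galois representation, that no denominator is needed to write an integral Tate class in terms of Hirzebruch--Zagier cycles.

\subsection{The integral Tate conjecture for Hilbert modular varieties}
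Let $F$ be a totally real field of degree $d$. Let $E$ be a totally real quadratic extension of $F$, with Galois involution $\s$, quadratic character $\alpha$ and relative discriminant $\fd$. Let $p\geq 7$ be a prime unramified in $E$, and let $\n\subset\OO_F$ be a squarefree ideal prime to $p\fd$. The Hilbert modular variety $Y=Y_E$ is the quasi-projective variety over $\Q$, of dimension $2d$, with complex points
$$
Y(\CC)=\PGL_2(E)\bs (\CC-\R)^{2d}\times\PGL_2(\A_{E,f})/K_0(\n).
$$
Let $\OO$ be the ring of integers of a large enough $p$-adic field. The singularities of $Y$ are quotients by finite groups of order prime to $p$, so cycles of codimension $d$ have classes in $H^{2d}(Y_{\overline\Q},\OO(d))$. An element of this group is a \emph{Tate class} if it is fixed by an open subgroup of $\Gal(\overline\Q/\Q)$. The \emph{integral Tate conjecture} is the assertion that every Tate class is an $\OO$-linear combination of cycle classes.

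For divisors, the integral assertion is a formal consequence of the rational one. In higher codimension it is not, and it is false for some smooth projective varieties \cite{AH62}. For Hilbert modular varieties the difficulty comes from congruences. Hirzebruch--Zagier cycles are supported on the eigenforms which are base changes from $F$. These may be congruent modulo $p$ to one another, and to eigenforms which are not base changes. It is then not clear that a combination of cycles cannot become divisible by $p$ in cohomology. Our hypotheses allow both kinds of congruences. For $d\geq2$ we know of no earlier integral result at such primes. (For the special fibres of Hilbert modular surfaces at inert primes, see \cite{Li16}.)

\subsection{Main results}
Let $f$ be a Hilbert newform over $F$ of parallel weight $2$, level $\n$ and trivial central character, and let $\rb$ be its residual Galois representation. We assume throughout that:
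\begin{itemize}
\item[(H1)] the image of $\rb$ contains a conjugate of $\SL_2(\FF_p)$;
\item[(H2)] $\rb$ is ramified at every prime dividing $\n$;
\item[(H3)] $d$ is even or $\n\neq\OO_F$.
\end{itemize}
Let $f_E$ be the base change of $f$, let $\m$ be the corresponding maximal ideal of the Hecke algebra of $Y$, and let $\TT_E$ be the localized Hecke algebra. We put
$$
H=H^{2d}(Y_{\overline\Q},\OO(d))_\m
$$
and we write $\Tate(H)$ for the submodule of Tate classes. The inclusion of $\PGL_{2/F}$ in $\PGL_{2/E}$ and the character $\alpha$ define a twisted Hirzebruch--Zagier cycle (see \S\ref{cycle}). Let $z\in H$ be its class.

Let $\widetilde E$ be the Galois closure of $E$ over $\Q$. Each embedding $\tau:F\to\overline\Q$ gives a representation $\rb^\tau$ of $\Gal(\overline\Q/\widetilde E)$. The following condition prevents Tate classes from coming from other subfields:
\begin{itemize}
\item[(H4)] the $d$ representations $\Ad\rb^\tau$ have pairwise non-isomorphic semisimplifications.
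\end{itemize}

\begin{mainthm}[Theorem \ref{tate}]\label{A}
Assume \textup{(H1)--(H4)}. Then $\Tate(H)=\TT_E\cdot z$. In particular, the integral Tate conjecture holds for $H$.
\end{mainthm}

Condition (H4) fails when $d>1$ and $f$ comes from $\Q$. If $E$ is biquadratic, the additional Tate classes are provided by the other quadratic subfields, and we show that this remains true integrally.

\begin{mainthm}[Theorem \ref{biquadratic}]\label{B}
Let $E$ be a real biquadratic field. Let $f_0$ be a newform of weight $2$ on $\Gamma_0(N)$, where $N$ is squarefree and prime to the discriminant $D_E$. Let $p\geq7$ be a prime not dividing $ND_E$ at which $f_0$ satisfies \textup{(H1)} and \textup{(H2)}. Let $Y$ be the Hilbert modular fourfold of level $N$, and let $\m$ correspond to the base change of $f_0$. Then
$$
\Tate\big(H^4(Y_{\overline\Q},\OO(2))_\m\big)=\TT_Ez_1+\TT_Ez_2+\TT_Ez_3,
$$
where $z_1,z_2,z_3$ are the Hirzebruch--Zagier classes of the three quadratic subfields.
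\end{mainthm}

\subsection{Primitivity of Hirzebruch--Zagier cycles}
Both theorems follow from a statement which does not need (H4). The partial complex conjugations split $H$ into eigenspaces $H^\e$, where $\e=(\e_w)$ is a family of signs indexed by the real places of $E$. Write $z^\e$ for the components of $z$. We call $\e$ \emph{balanced} if $\e_{\s w}=-\e_w$ for all $w$. Let $\TT_F$ be the localized Hecke algebra of $f$, which is a quotient of $\TT_E$. Let $\eta_F$ and $\eta_E$ be the congruence numbers of $f$ and $f_E$, and let $\varpi$ be a uniformizer of $\OO$.

\begin{mainthm}[Theorem \ref{primitivity}]\label{C}
Assume \textup{(H1)--(H3)}. The action of $\TT_E$ on $z$ factors through $\TT_F$, and for every balanced $\e$ the map
$$
\TT_F/\varpi\longrightarrow H^\e/\varpi,\qquad t\longmapsto tz^\e
$$
is injective. Moreover, up to a $p$-adic unit,
$$
\frac{L(1,\Ad f\otimes\alpha)}{L(1,\Ad f)}\sim\frac{\eta_E}{\eta_F^2}.
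$$
\end{mainthm}

For $F=\Q$ the last formula is a form of the theorem of Tilouine and Urban \cite{TU22}, which settled a conjecture of Hida \cite{Hi99}. Over a totally real field, a comparison of periods under quadratic base change was obtained by Lv and Xie \cite{LX25} from the anticyclotomic main conjecture. We do not use a main conjecture, and $f$ need not be ordinary at $p$.

\subsection{Strategy of the proof of Theorem \ref{C}}
Integration over the cycle is an integral linear form which kills the eigenforms not fixed by $\s$. This forces the self-intersection of the $f_E$-part of $z$ to be divisible by $\eta_E/\eta_F^2$. We observe that if the quotient is a unit, then the map in Theorem \ref{C} is non-zero on the socle of the Gorenstein ring $\TT_F/\varpi$, and so is injective. Thus a single number controls the whole lattice.

By the Rankin--Selberg method, this number is the ratio of $L$-values above. To bound it in the other direction, we compare toric periods on definite quaternion algebras over $F$ and over $E$. The periods over $E$ are integral, and we find a character for which the two relevant periods over $F$ are units.

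The twisted linear form is due to Hida \cite{Hi99}. The idea of combining it with anticyclotomic non-vanishing modulo $p$ is due to Tilouine and Urban \cite{TU22}. Our proof of the non-vanishing follows the method of Vatsal \cite{Va03}, Cornut--Vatsal \cite{CV05}, Chida--Hsieh \cite{CH18} and Hung \cite{Hu17}. We include it because we need a version with a genus character.

\subsection{Comments}
We do not prove the integral Tate conjecture for the whole cohomology of $Y$. Nothing is claimed at Eisenstein or non-minimal ideals, or at ideals which descend to $F$ only with a non-trivial central character or after a twist. When (H4) fails, there can be Tate classes outside the rational span of Hirzebruch--Zagier cycles \cite{Ra04}. In that case Theorem \ref{C} still shows that an element of $H$ with a non-zero multiple in $\TT_Ez$ lies in $\TT_Ez$.

\subsection{Outline}
Section \ref{hecke} collects the properties of the Hecke modules and gives a numerical criterion for primitivity. Section \ref{intersection} computes the self-intersection of $z$. Section \ref{divisibility} proves the reverse divisibility and Theorem \ref{C}. Theorems \ref{A} and \ref{B} are proved in Section \ref{tateclasses}.

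\subsection{Notation and conventions}
We fix an isomorphism $\overline\Q_p\simeq\CC$. For complex numbers $x,y$, we write $x\mid y$ if $y\in\overline\Z_p\,x$, and $x\sim y$ if $y\in\overline\Z_p^\times x$. The residue field of $\OO$ is $k$. Our statements are insensitive to enlarging $\OO$, and we do so freely.

For a number field $L$, we write $G_L$ for its absolute Galois group, $D_L$ for its discriminant and $\mathfrak D_L$ for its different. The norm of a prime $v$ is $q_v$. A hat denotes the tensor product with $\widehat\Z$. We put $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$.

All newforms have parallel weight $2$ and trivial central character. For a newform $g$, we write $\lambda_g(\fa)$ for its Hecke eigenvalues in the unitary normalization, with $\lambda_g(\fa)=0$ if $\fa$ is not integral. Its Galois representation $\rho_g$ is normalized to have cyclotomic determinant, and $\Ad$ is the three-dimensional adjoint representation. The $L$-functions are primitive, are centred at $1/2$, and have no archimedean factors.

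\section{Cohomology groups and Hecke algebras}\label{hecke}

In this section we show that the Hecke modules we use are free, and we derive a criterion for primitivity. The letter $L$ denotes $F$ or $E$. In the setting of Theorem \ref{B} it may denote any subfield of $E$, with $\n=N\OO_L$. We put $n=[L:\Q]$, and we let $f_L$ be the newform under consideration over $L$. Conditions (H1) and (H2) hold for $f_L$, because $\SL_2(\FF_p)$ is perfect and the extensions involved are unramified at $\n$.

Let $\TT_L$ be the $\OO$-algebra generated by the Hecke operators $T_v$, $v\nmid p\n$, on cusp forms of level $\n$, localized at the maximal ideal $\m$ of $f_L$. It is reduced, finite and flat over $\OO$. By (H2), all its eigenforms are new of level $\n$.

\subsection{Cohomology groups}
An element of order $p$ in $\PGL_2(L)$, or in an inner form of it, would give $\zeta_p+\zeta_p^{-1}\in L$. This is impossible since $p$ is unramified in $L$. So at every level, the isotropy groups of the Hilbert modular variety $Y_L$ of $\PGL_{2/L}$ have order prime to $p$, and Poincar\'e duality holds over $\OO$ and over $k$.

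\begin{lemma}\label{vanishing}
At any level, the groups $H^i_c(Y_L,k)_\m$ and $H^i(Y_L,k)_\m$ vanish for $i\neq n$, and the natural map between them is an isomorphism for $i=n$.
\end{lemma}

\begin{proof}
For a Hilbert modular variety $X$ of $\GL_{2/L}$ with neat level, and an ideal whose Galois representation has non-solvable image, this is the main theorem of Caraiani and Tamiozzo \cite{CT23}. Our $Y_L$ is the quotient of such an $X$ by a finite group whose stabilizers have order prime to $p$. The Hochschild--Serre spectral sequence gives the assertions for $i\leq n$. Poincar\'e duality gives them for $i>n$.
\end{proof}

Hence $H^n(Y_L,\OO)_\m$ is free over $\OO$, and cup product is a perfect pairing $\langle\,,\rangle$ on it, for which the $T_v$ are self-adjoint. For a real place $w$, let $c_w$ be complex conjugation in the variable indexed by $w$. These involutions of $Y_L(\CC)$ commute with the $T_v$ and generate a group $C\simeq\{\pm1\}^n$. Let $H_L^\e$ be the eigenspace on which each $c_w$ acts by $\e_w$. Every eigenform of $\TT_L$ occurs once in each $H_L^\e$. Since $c_w$ reverses the orientation, the pairing puts $H_L^\e$ and $H_L^{-\e}$ in duality. We trivialize Tate twists in Betti cohomology, so that $H^\e=H_E^\e$.

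Let $B$ be a totally definite quaternion algebra over $L$ whose discriminant divides $\n$, and let $R\subset B$ be an Eichler order of reduced discriminant $\n$. We write $M_B$ for the localization at $\m$ of the module of $\OO$-valued functions on the finite set $B^\times\bs\widehat B^\times/\widehat L^\times\widehat R^\times$. It carries the perfect pairing
$$
\langle\ph,\ph'\rangle=\sum_x w_x^{-1}\ph(x)\ph'(x),
$$
where $w_x$ is the order of the stabilizer of $x$ in $B^\times/L^\times$. By the Jacquet--Langlands correspondence, every eigenform of $\TT_L$ occurs once in $M_B$.

\subsection{Freeness over the Hecke algebra}
A deformation of $\rb|_{G_L}$ is \emph{minimal} if it has cyclotomic determinant, is finite flat above $p$, is unipotent on inertia at the primes dividing $\n$, and is unramified elsewhere.

\begin{prop}\label{TW}
The ring $\TT_L$ is a complete intersection, and is the universal minimal deformation ring of $\rb|_{G_L}$. The modules $M_B$ and $H_L^\e$ are free of rank one over $\TT_L$.
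\end{prop}

\begin{proof}
This is the minimal case of the Taylor--Wiles method. See \cite{Fu06} for $M_B$, and \cite{Dim09} for $H_L^\e$ under stronger assumptions on the image. We explain why the method applies to both modules here. Let $M$ be one of them, and let $\mathcal R$ be the minimal deformation ring, which surjects onto $\TT_L$.

By (H1) and $p\geq7$, there is an integer $r$ with the following property (\cite[Theorem 2.49]{DDT}; see \cite{Fu06} and \cite[\S3.2]{Ki09} for totally real fields). For each $j$ there is a set $Q$ of $r$ primes $v\nmid p\n$, with $q_v\equiv1\bmod p^j$ and with $\rb(\mathrm{Frob}_v)$ having distinct eigenvalues, such that the deformation ring $\mathcal R_Q$ allowing ramification at $Q$ is a quotient of $\OO[[x_1,\dots,x_r]]$. It is an algebra over $\OO[\Delta_Q]$, where $\Delta_Q$ is the maximal $p$-quotient of $\prod_{v\in Q}(\OO_L/v)^\times$, and its quotient by the augmentation ideal is $\mathcal R$.

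Let $K_Q$ be the kernel of the map $K_0(\n Q)\to\Delta_Q$ given by the ratio of the diagonal entries. Let $M_Q$ be the analogue of $M$ at level $K_Q$, localized also at one eigenvalue of $U_v$ for each $v\in Q$. As the isotropy groups have order prime to $p$, the group $\Delta_Q$ acts freely on the space of level $K_Q$. The cohomology of this space is therefore computed by a perfect complex of $\OO[\Delta_Q]$-modules. Its reduction modulo the maximal ideal of $\OO[\Delta_Q]$ computes the cohomology with coefficients in $k$ at level $K_0(\n Q)$. After localization, the latter lies in a single degree: this is trivial for $B$, and is Lemma \ref{vanishing} for $Y_L$. So $M_Q$ is free over $\OO[\Delta_Q]$, and its coinvariants form the module of level $K_0(\n Q)$. That module is isomorphic to $M$ through the degeneracy maps, because the Frobenius eigenvalues are distinct. As $M_Q$ is torsion-free, the Galois representations of classical forms make it an $\mathcal R_Q$-module, compatibly with $\OO[\Delta_Q]$.

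Diamond's criterion \cite[Theorem 2.1]{Dia97} says that, given such data for all $j$, the ring $\mathcal R$ is a complete intersection and $M$ is free over $\mathcal R$. Hence $\mathcal R=\TT_L$, and the rank is one.
\end{proof}

\subsection{Base change for Hecke algebras}

\begin{lemma}\label{descent}
Let $L\subset E$ be as above and let $\Gamma=\Gal(E/L)$. Base change identifies $\TT_L$ with $\TT_E/I_L$, where $I_L$ is the ideal generated by the elements $\gamma(t)-t$, for $\gamma\in\Gamma$ and $t\in\TT_E$. In particular, $\rank_\OO\TT_L$ is the number of $\Gamma$-invariant eigenforms of $\TT_E$.
\end{lemma}

\begin{proof}
By Proposition \ref{TW}, we must show that a $\Gamma$-invariant minimal deformation $\rho:G_E\to\GL_2(A)$ extends uniquely to a minimal deformation of $\rb|_{G_L}$. Consider the group of pairs $(\gamma,X)\in G_L\times\GL_2(A)$ such that $X$ lifts $\rb(\gamma)$ and $X\rho(h)X^{-1}=\rho(\gamma h\gamma^{-1})$ for all $h\in G_E$. By invariance and Schur's lemma, its quotient by the graph of $\rho$ is a central extension of $\Gamma$ by $1+\m_A$. Since $\Gamma$ is a $2$-group, there is a unique splitting. This gives a unique extension of $\rho$ lifting $\rb$.

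The determinant of the extension differs from the cyclotomic character by a character $\Gamma\to1+\m_A$, which is trivial. At $v\nmid p\n$, the image of inertia is a $2$-group inside a pro-$p$ group, so it is trivial. Finally, the conditions at $p\n$ can be checked after an unramified extension.
\end{proof}

\subsection{Congruence numbers and perfect pairings}
Let $e_L\in\TT_L[1/p]$ be the idempotent of $f_L$. The congruence number $\eta_L\in\OO$ is defined up to a unit by
$$
\TT_L\cap\OO[1/p]\,e_L=\OO\,\eta_Le_L.
$$
Let $M$ and $M'$ be free $\TT_L$-modules of rank one, in perfect Hecke-equivariant duality. Let $x_0\in M$ and $y_0\in M'$ be generators of the $f_L$-eigenlattices. Then $\OO y_0$ is dual to $e_LM$, and $\OO x_0=\eta_Le_LM$. Therefore
\begin{equation}\label{pairing}
\langle x_0,y_0\rangle\sim\eta_L.
\end{equation}
From now on we write $e=e_E$.

\begin{lemma}\label{criterion}
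Let $x\in H^\e$ and $y\in H^{-\e}$ be killed by $I_F$. Then $\eta_E/\eta_F^2$ divides $\langle ex,ey\rangle$. If the quotient is a unit, then the map $\TT_F/\varpi\to H^\e/\varpi$, $t\mapsto tx$, is injective.
\end{lemma}

\begin{proof}
The element $t_0=\eta_Fe_F$ of $\TT_F$ acts on $x$ and $y$ as $\eta_Fe$. Hence $\eta_Fex=ax_0$ and $\eta_Fey=by_0$ with $a,b\in\OO$, where $x_0$ and $y_0$ generate the $f_E$-eigenlattices. By \eqref{pairing},
$$
\eta_F^2\langle ex,ey\rangle\sim ab\,\eta_E.
$$
This proves the first assertion.

Suppose that $ab$ is a unit. The image of $t_0$ in $\TT_F/\varpi$ is non-zero and is killed by the maximal ideal. This ring is Gorenstein, so its socle is one-dimensional and is spanned by $t_0$. Every non-zero ideal therefore contains $t_0$. But $t_0x=ax_0$ is non-zero modulo $\varpi$, so the kernel of the map is zero.
\end{proof}

\section{A self-intersection formula for Hirzebruch--Zagier cycles}\label{intersection}

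In this section we define $z$ and compute $\langle ez^\e,ez^{-\e}\rangle$ up to a $p$-adic unit. The integrals are those of Asai \cite{As77}, Flicker \cite{Fl88} and Hida \cite{Hi99}. We give the computation in order to keep track of the constants. We use without comment that $2$, $D_F$, $D_E$ and the $q_v$ for $v\mid\n\fd$ are $p$-adic units.

\subsection{The twisted Hirzebruch--Zagier cycle}\label{cycle}
Choose $\delta\in E^\times$ with $\s(\delta)=-\delta$. Put $\psi(x)=\psi_\Q(\Tr_{E/\Q}(\delta x))$, where $\psi_\Q$ is the standard character of $\A_\Q/\Q$. Locally, the relative different is generated by an element of trace zero. Hence $\delta\mathfrak D_E=\fc\OO_E$ for a fractional ideal $\fc$ of $F$.

For $v\mid\fd$, choose $b_v\in E_v$ such that $\fc^{-1}\fd\OO_v$ is the largest fractional ideal of $F_v$ on which $a\mapsto\psi(ab_v)$ is trivial. This is possible because the trace is surjective. Put $u=\prod_{v\mid\fd}n(b_v)$. Let $K'\subset\PGL_2(\widehat\OO_F)$ be equal to $K_0(\n)$ away from $\fd$. At $v\mid\fd$, take for $K'_v$ an open subgroup of the first principal congruence subgroup, so small that $\alpha\circ\det$ is trivial on it and $u^{-1}K'_vu\subset\PGL_2(\OO_{E_v})$.

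Let $Y'$ be the Hilbert modular variety of $\PGL_{2/F}$ of level $K'$. The diagonal embedding followed by right translation by $u$ is a finite morphism $Y'\to Y$. The function $\alpha\circ\det$ is constant on each geometric component of $Y'$. We define $Z$ to be the push-forward of the sum of these components, weighted by $\alpha\circ\det$. We let $z\in H$ be its class. For a cuspidal harmonic form $\omega$ belonging to $\m$, we have $\langle z,\omega\rangle=\int_Z\omega$.

\begin{lemma}\label{support}
The class $z$ is killed by $I_F$, and $z^\e=0$ unless $\e$ is balanced.
\end{lemma}

\begin{proof}
Suppose that $z$ has a non-zero component at an eigenform $g$, with automorphic representation $\Pi$. Then the period over $\PGL_2(F)\bs\PGL_2(\A_F)$ against $\alpha\circ\det$ is non-zero on $\Pi$. At a prime $v$ which splits into $w$ and $\s w$, this gives a non-zero invariant pairing between $\Pi_w$ and $\Pi_{\s w}$. So $\Pi_{\s w}\simeq\Pi_w^\vee\simeq\Pi_w$, and $g^\s=g$ by strong multiplicity one. Thus $I_F$ kills this component. As $H$ is torsion-free, $I_Fz=0$.

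The map $c_wc_{\s w}$ preserves the orientation of $Y$, and it sends $Z$ to $Z$ with the opposite orientation. So it acts on $z$ by $-1$, which is the second assertion.
\end{proof}

\subsection{The Petersson norm as an adjoint $L$-value}
Let $L$ be $F$ or $E$, of degree $n$. On Hilbert modular varieties we use the measure $d\mu=\prod_wdx_wdy_w/(\pi y_w^2)$. By Siegel's formula, the volume at level one is a power of $2$ times $|\zeta_L(-1)|$. At level $K\subset\PGL_2(\widehat\OO_L)$, the functional equation gives
\begin{equation}\label{volume}
\vol\sim\pi^{-2n}\zeta_L(2)\,[\PGL_2(\widehat\OO_L):K].
\end{equation}

Let $\Phi$ be a smooth rapidly decreasing function on such a variety. Write $\mu(\Phi)$ for its mean value and $\Phi_0(a)=\int_{L\bs\A_L}\Phi(n(x)\diag(a,1))\,dx$ for its constant term. Normalize $d^\times a$ so that it gives each $\OO_v^\times$ volume one and equals $dy/|y|$ at the real places. The Rankin--Selberg method gives
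\begin{equation}\label{RS}
\Res_{s=1}\int_{L^\times\bs\A_L^\times}\Phi_0(a)|a|^{s-1}d^\times a=D_L^{1/2}\cdot\Res_{s=1}\zeta_L(s)\cdot\mu(\Phi).
\end{equation}
Indeed, the integral unfolds the pairing of $\Phi$ with an Eisenstein series whose residue at $s=1$ is constant. So the left side is a multiple of $\mu(\Phi)$. The multiple does not depend on the level, and at level one it is classically the volume of $L^\times\bs\A_L^1$.

Let $\delta\in L^\times$ be arbitrary for the moment, and define $\psi$ by the formula of \S\ref{cycle}. Let $\phi$ be the automorphic form attached to $f_L$ which is new at the finite places and has weight $2\,\mathrm{sgn}(\delta_w)$ at each real place $w$. We normalize it so that its $\psi$-Whittaker function satisfies
$$
W(\diag(a,1))=\frac{\lambda_{f_L}(a\delta\mathfrak D_L)}{\mathrm N(a\delta\mathfrak D_L)^{1/2}}\prod_{w\mid\infty}|\delta_w|a_w\,e^{-2\pi|\delta_w|a_w}
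$$
if all the $a_w$ are positive, and vanishes otherwise. For $\delta=1$ this is the normalized holomorphic newform.

\begin{lemma}\label{petersson}
We have $\int_{Y_L}|\phi|^2d\mu\sim\pi^{-4n}L(1,\Ad f_L)$.
\end{lemma}

\begin{proof}
For $\Phi=|\phi|^2$, the integral in \eqref{RS} is $\int_{\A_L^\times}|W(\diag(a,1))|^2|a|^{s-1}d^\times a$. Each real place contributes $(4\pi)^{-2}$ at $s=1$. Up to a factor equal to $1$ at $s=1$, the finite places contribute
$$
\sum_\fa\lambda_{f_L}(\fa)^2\,\mathrm N\fa^{-s}=L(s,\Ad f_L)\prod_{v\nmid\n}(1+q_v^{-s}).
$$
So $\mu(\Phi)\sim\pi^{-2n}L(1,\Ad f_L)\,\zeta_L(2)^{-1}\prod_{v\mid\n}(q_v+1)^{-1}$. Multiply by the volume \eqref{volume}.
\end{proof}

\subsection{The period as a twisted adjoint $L$-value}
We return to $L=E$, with $\delta$ as in \S\ref{cycle}. The weights of $\phi$ at $w$ and $\s w$ are then opposite, so $\Phi(g)=\phi(gu)\,\alpha(\det g)$ is a function on $Y'(\CC)$.

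\begin{lemma}\label{asai}
We have $\int_{Y'}\Phi\,d\mu\sim\pi^{-4d}L(1,\Ad f\otimes\alpha)$.
\end{lemma}

\begin{proof}
For $\xi\in E$, the character $x\mapsto\psi(\xi x)$ is trivial on $\A_F$ exactly when $\xi\in F$. So the integral in \eqref{RS}, taken over $F$, is
$$
\int_{\A_F^\times}W(\diag(a,1)u)\,\alpha(a)|a|^{s-1}d^\times a.
$$
Each real place contributes $(4\pi)^{-2}$ at $s=1$. The finite factors below are given up to a factor equal to $\pm1$ at $s=1$.

Let $v\nmid\fd$ and put $X=q_v^{-s}$. The local factor is $\sum_{j\geq0}\lambda_{f_E}(v^j\OO_E)\alpha(v)^jX^j$. If $v\nmid\n$ and $\beta^{\pm1}$ are the Satake parameters of $f$, it equals
$$
\frac{1+X}{(1-\beta^2X)(1-X)(1-\beta^{-2}X)}\qquad\text{or}\qquad\frac1{(1+\beta^2X)(1+\beta^{-2}X)},
$$
according as $v$ is split or inert. In both cases this is $(1+X)L_v(s,\Ad f\otimes\alpha)$. If $v\mid\n$, it equals $(1-\alpha(v)X/q_v)^{-1}=L_v(s,\Ad f\otimes\alpha)$.

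Let $v\mid\fd$, so that $L_v(s,\Ad f\otimes\alpha)=1$. Translation by $u$ multiplies the integrand by $\psi(ab_v)$. Since $\alpha_v$ has conductor $\fd_v$, only the elements with $a\OO_v=\fc^{-1}\OO_v$ contribute. The local factor is a quadratic Gauss sum divided by $\#(\OO_v/\fd_v)^\times$, so it is $\sim(q_v-1)^{-1}$.

Altogether,
$$
\mu(\Phi)\sim\pi^{-2d}\,\frac{L(1,\Ad f\otimes\alpha)}{\zeta_F(2)}\prod_{v\mid\n}(q_v+1)^{-1}\prod_{v\mid\fd}(q_v^2-1)^{-1}.
$$
The index of $K'$ is $\sim\prod_{v\mid\n}(q_v+1)\prod_{v\mid\fd}(q_v^2-1)$. We conclude by \eqref{volume}.
\end{proof}

\subsection{The self-intersection formula}

\begin{prop}\label{selfintersection}
For every balanced $\e$,
$$
\langle ez^\e,ez^{-\e}\rangle\sim\frac{L(1,\Ad f\otimes\alpha)}{L(1,\Ad f)}.
$$
\end{prop}

\begin{proof}
Consider the harmonic form
$$
\omega=\phi\cdot\bigwedge_w\frac{dx_w+i\,\mathrm{sgn}(\delta_w)\,dy_w}{\sqrt\pi\,y_w}.
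$$
The line $eH^\e\otimes\CC$ is spanned by $\omega^\e=\sum_{c\in C}\e(c)\,c^*\omega$.

For reasons of type, $c^*\omega$ restricts to zero on $Z$ unless $c$ lies in the subgroup generated by the $c_wc_{\s w}$. On this subgroup, $\e$ and $-\e$ both agree with the action on the orientation of $Z$. Hence
$$
\int_Z\omega^{\pm\e}=2^d\int_Z\omega\sim\int_{Y'}\Phi\,d\mu.
$$
Likewise $\omega\wedge c^*\omega=0$ unless $c=\prod_wc_w$. In that case $c^*\omega=\pm\overline\omega$, because the Hecke eigenvalues are real. Hence
$$
\langle\omega^\e,\omega^{-\e}\rangle=\pm2^{2d}\int_Y\omega\wedge\overline\omega\sim\int_Y|\phi|^2d\mu.
$$
Since the two eigenspaces are lines, Lemmas \ref{petersson} and \ref{asai} give
$$
\langle ez^\e,ez^{-\e}\rangle=\frac{\int_Z\omega^\e\cdot\int_Z\omega^{-\e}}{\langle\omega^\e,\omega^{-\e}\rangle}\sim\frac{L(1,\Ad f\otimes\alpha)^2}{L(1,\Ad f_E)}.
$$
It remains to use the factorization
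\begin{equation}\label{artin}
L(1,\Ad f_E)=L(1,\Ad f)\,L(1,\Ad f\otimes\alpha).\qedhere
\end{equation}
\end{proof}

\section{A divisibility of twisted adjoint $L$-values}\label{divisibility}

In this section we show that the number in Proposition \ref{selfintersection} divides $\eta_E/\eta_F^2$, and we deduce Theorem \ref{C}.

\subsection{Toric periods and central values}
Let $L$ be $F$ or $E$, of degree $n$. Let $K/L$ be a CM quadratic extension unramified at $p\n$, such that the number of primes dividing $\n$ which are inert in $K$ has the parity of $n$. Let $B$ be the totally definite quaternion algebra ramified at exactly these finite primes. We embed $K$ in $B$ and choose the Eichler order $R$ so that it contains $\OO_K$. Let $\ph_L\in M_B$ generate the $f_L$-eigenlattice.

Let $\chi$ be a character of $\widehat K^\times/K^\times\widehat L^\times$ whose conductor $\mathfrak f\subset\OO_L$ is prime to $p\n$. Let $\OO_{\mathfrak f}=\OO_L+\mathfrak f\OO_K$. Choose $x\in\widehat B^\times$, trivial outside $\mathfrak f$, with $\widehat K\cap x\widehat Rx^{-1}=\widehat\OO_{\mathfrak f}$. The toric period of a function $\ph$ is
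$$
P_\chi(\ph)=\sum_{t\in\widehat K^\times/K^\times\widehat L^\times\widehat\OO_{\mathfrak f}^\times}\chi(t)\,\ph(tx).
$$

We use the explicit Waldspurger formula of Cai, Shu and Tian \cite[Theorems 1.8 and 1.10]{CST14}. In this setting it reads
$$
L(\tfrac12,f_L\times\chi)=\kappa\cdot\pi^{2n}(f_L,f_L)\cdot\frac{P_\chi(\ph_L)P_{\chi^{-1}}(\ph_L)}{\langle\ph_L,\ph_L\rangle}.
$$
Here $(f_L,f_L)$ is the Petersson norm on $Y_L$ for the measure $\prod dx\,dy/y^2$. The constant $\kappa$ is a product of half-integral powers of $2$, $|D_K|$, $D_L$, $\mathrm N\mathfrak f$ and $[\OO_{\mathfrak f}^\times:\OO_L^\times]$. It is a $p$-adic unit, as $p$ is unramified in $K$. By Lemma \ref{petersson} and \eqref{pairing}, we obtain
\begin{equation}\label{waldspurger}
\pi^n\,\eta_L\,\frac{L(\frac12,f_L\times\chi)}{L(1,\Ad f_L)}\sim P_\chi(\ph_L)P_{\chi^{-1}}(\ph_L).
\end{equation}
In particular, the left side is $p$-integral.

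\subsection{Non-vanishing modulo $p$}
Now take $L=F$. Choose a prime $\fl\nmid2p\n$ of $F$ which splits in $K$ and has $F_\fl=\Q_\ell$. We identify $R_\fl$ with $M_2(\Z_\ell)$ in such a way that $K_\fl$ is the diagonal algebra. For the conductor $\fl^m$ we may then take $x=x_m:=n(\ell^{-m})$. Put
$$
G_\infty=\widehat K^\times\big/K^\times\widehat F^\times\prod_{v\neq\fl}\OO_{K_v}^\times .
$$
The map $a\mapsto\diag(a,1)$ from $\Z_\ell^\times$ to $G_\infty$ has finite kernel and finite cokernel. So $G_\infty\simeq\Delta\times\Z_\ell$, where $\Delta$ is the finite torsion subgroup. Let $G_m$ be the quotient of $G_\infty$ by the image of $1+\ell^m\Z_\ell$. It is the group over which $P_\chi$ is summed when $\chi$ has conductor $\fl^m$.

We need the following consequence of Ratner's theorem.

\begin{theorem}[{Cornut--Vatsal \cite[Corollary 2.10]{CV05}}]\label{CV}
Let $U\subset\widehat B^\times$ be a compact open subgroup. Let $\Sigma\subset\widehat K^\times$ be a finite set such that no quotient of two distinct elements of $\Sigma$ has its $\fl$-component in $K^\times F_\fl^\times$. Then, for all large $m$, the set
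$$
\{(\gamma\tau x_m)_{\tau\in\Sigma}:\gamma\in\widehat K^\times\}\subset(B^\times\bs\widehat B^\times/U)^\Sigma
$$
is a union of fibres of the reduced norm map to $(F_+^\times\bs\widehat F^\times/\nr U)^\Sigma$.
\end{theorem}

\begin{prop}\label{nonvanishing}
Let $\chi_0:G_\infty\to\{\pm1\}$ be an everywhere unramified character. For all but finitely many finite order characters $\nu$ of $G_\infty/\Delta$, the period $P_{\chi_0\nu}(\ph_F)$ is a $p$-adic unit.
\end{prop}

\begin{proof}
We may assume that $k$ contains the $\ell$-th roots of unity. Let $\ph\neq0$ be the reduction of $\ph_F$, and let $V$ be the $k$-span of its right translates. Each element of $V$ is an eigenvector of $T_v$, with eigenvalue $\Tr\rb(\mathrm{Frob}_v)$, for almost all $v$. Let $\alpha_K$ be the quadratic character of $K/F$, and let $\widehat B^+$ be the kernel of $\alpha_K\circ\nr$ on $\widehat B^\times$. We first record two facts.
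\begin{itemize}
\item[(a)] \emph{If $B$ is split at $v$, no non-zero element of $V$ is invariant under $\SL_2(F_v)$.} By strong approximation, such an element factors through the reduced norm. Its $T_w$-eigenvalue is then $1+q_w$ for almost all $w$ split in some abelian extension. So $\rb$ becomes reducible over that extension, contrary to (H1).
\item[(b)] \emph{No non-zero element of $V$ vanishes on $\widehat B^+$.} Such an element changes sign when it is multiplied by $\alpha_K\circ\nr$. This forces $\rb\simeq\rb\otimes\alpha_K$, contrary to (H1).
\end{itemize}

\emph{Step 1: the ramified primes.} Let $S$ be the set of primes ramified in $K/F$. For $v\in S$, let $\tau_v$ be a uniformizer of $K_v$. These elements generate a $2$-group $\Delta_0\subset\Delta$. Put
$$
\ph_1=\prod_{v\in S}\big(1+\chi_0(\tau_v)\tau_v\big)\cdot\ph .
$$
A vector which is fixed by $R_v^\times$ and is an eigenvector of $\tau_v$ is fixed by two distinct maximal compact subgroups of $\GL_2(F_v)$, hence by $\SL_2(F_v)$. Applying (a) at each $v\in S$ in turn, we get $\ph_1\neq0$. Moreover $\tau_v\ph_1=\chi_0(\tau_v)\ph_1$, and $P_{\chi_0\nu}(\ph_1)=2^{\#S}P_{\chi_0\nu}(\ph)$.

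Let $\Sigma\subset\widehat K^\times$ be a set of representatives of $\Delta/\Delta_0$ containing $1$. We check that it satisfies the hypothesis of Theorem \ref{CV}. Let $\tau$ have finite order in $G_\infty$ and $\fl$-component in $K^\times F_\fl^\times$. Changing $\tau$ within its class, we may assume that this component is $1$. Some power of $\tau$ lies in $\beta\widehat F^\times\prod_{v\neq\fl}\OO_{K_v}^\times$ with $\beta\in K^\times$. The $\fl$-component shows that $\beta\in F^\times$. So $\tau$ has finite order in each group $K_v^\times/F_v^\times\OO_{K_v}^\times$. Such a group is torsion-free for $v\notin S$ and is generated by $\tau_v$ for $v\in S$. Hence the class of $\tau$ lies in $\Delta_0$.

\emph{Step 2: a trace.} Let $\ell^c$ be the number of $\ell$-power roots of unity in $k$. For a primitive $\ell^c$-th root of unity $\zeta$, put
$$
\ph_\zeta=\sum_{a\bmod\ell^c}\zeta^a\,n(a\ell^{-c})\cdot\ph_1\in V.
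$$
These functions are permuted transitively by $\diag(\Z_\ell^\times,1)$. If they all vanished, $\ph_1$ would be fixed by $n(\ell^{-1})$. This element and $\SL_2(\Z_\ell)$ generate $\SL_2(\Q_\ell)$, so by (a) every $\ph_\zeta$ is non-zero.

Suppose that $P_{\chi_0\nu}(\ph_1)=0$, where $\nu$ has conductor $\fl^m$ and $m$ is large. Put $t_a=\diag(1+a\ell^{m-c},1)$. The subgroup of $G_m$ on which $\nu$ takes values in $k$ is $\Delta\times\{t_a:a\bmod\ell^c\}$, and $\nu(t_a)=\zeta^a$ for some primitive $\zeta$. We also have
$$
t_ax_m=x_m\,n(a\ell^{-c})\,t_a,\qquad t_a\in R_\fl^\times.
$$
The degree of $k(\nu)/k$ is a power of $\ell$, and a value of $\nu$ outside $k$ has trace zero. Multiply the relation $P_{\chi_0\nu}(\ph_1)=0$ by $\nu(\gamma)^{-1}$ and take the trace to $k$. Dividing by $\#\Delta_0$, we obtain
\begin{equation}\label{relation}
\sum_{\tau\in\Sigma}\chi_0(\tau)\,\ph_\zeta(\gamma\tau x_m)=0\qquad\text{for all }\gamma\in\widehat K^\times.
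\end{equation}

\emph{Step 3: conclusion.} Apply Theorem \ref{CV} with a group $U$ fixing all the $\ph_\zeta$. For large $m$, it allows us to replace the point $\gamma x_m$ in \eqref{relation} by any point in the same fibre of the reduced norm, without changing the other terms. So $\ph_\zeta$ is constant on each fibre above $F_+^\times\mathrm N_{K/F}(\widehat K^\times)$. By class field theory, these fibres cover $\widehat B^+$. Thus $h\ph_\zeta-\ph_\zeta$ vanishes on $\widehat B^+$ for every $h\in\SL_2(\Q_\ell)$. It is zero by (b), and this contradicts (a).
\end{proof}

\subsection{The main divisibility}

\begin{prop}\label{reverse}
The number $L(1,\Ad f\otimes\alpha)/L(1,\Ad f)$ divides $\eta_E/\eta_F^2$.
\end{prop}

\begin{proof}
By weak approximation and (H3), there is a CM quadratic extension $K/F$ such that:
\begin{itemize}
\item $K_v\simeq E_v$ for all $v\mid\fd$;
\item the primes dividing $p\n$ split in $K$, except that one prime dividing $\n$ is inert if $d$ is odd.
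\end{itemize}
Then \eqref{waldspurger} applies to $K/F$. It also applies to $KE/E$. Indeed, a prime of $E$ dividing $\n$ is inert in $KE$ only if it lies above a prime which splits in $E$, so such primes come in pairs.

The extension $KE/K$ is unramified. Its character $\chi_0=\alpha\circ\mathrm N_{K/F}$ is trivial on $\widehat F^\times$. Apply Proposition \ref{nonvanishing} to $\chi_0$ and to the trivial character. We find $\nu$ such that the periods of $\ph_F$ against the four characters $\nu^{\pm1}$ and $\chi_0\nu^{\pm1}$ are units. By \eqref{waldspurger} over $F$,
$$
\pi^{2d}L(\tfrac12,f_E\times\nu\circ\mathrm N_{KE/K})=\pi^{2d}L(\tfrac12,f\times\nu)\,L(\tfrac12,f\times\chi_0\nu)\sim\frac{L(1,\Ad f)^2}{\eta_F^2}.
$$
The character $\nu\circ\mathrm N_{KE/K}$ is trivial on $\widehat E^\times$ and unramified outside $\fl$. By \eqref{waldspurger} over $E$, the left side is divisible by $L(1,\Ad f_E)/\eta_E$. The proposition now follows from \eqref{artin}.
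\end{proof}

\begin{theorem}\label{primitivity}
Assume \textup{(H1)--(H3)}. For every balanced $\e$, the map $t\mapsto tz^\e$ induces an injection $\TT_F/\varpi\to H^\e/\varpi$. Moreover
$$
L(1,\Ad f\otimes\alpha)/L(1,\Ad f)\sim\eta_E/\eta_F^2.
$$
\end{theorem}

\begin{proof}
By Lemma \ref{support}, we may apply Lemma \ref{criterion} to $z^\e$ and $z^{-\e}$. So $\eta_E/\eta_F^2$ divides $\langle ez^\e,ez^{-\e}\rangle$. Propositions \ref{selfintersection} and \ref{reverse} give the opposite divisibility. This proves the formula, and the second part of Lemma \ref{criterion} gives the injectivity.
\end{proof}

\section{Integral Tate classes}\label{tateclasses}

We now bound the rank of $\Tate(H)$ and deduce Theorems \ref{A} and \ref{B}. In both cases we use the following form of Nakayama's lemma. If a submodule of $\Tate(H)$ has an image in $H/\varpi$ of dimension at least $\rank_\OO\Tate(H)$, then it is equal to $\Tate(H)$.

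\subsection{Tate classes attached to an eigenform}
Let $g$ be an eigenform of $\TT_E$, and let $H[g]$ be its component in $H[1/p]$. By \cite{BL84} (see also \cite{Ne18}), on an open subgroup of $G_\Q$ the semisimplification of $H[g]$ is
$$
\Big(\bigotimes_{\tau:E\to\overline\Q}\rho_g^\tau\Big)(-d).
$$
Call two embeddings $\tau,\tau'$ \emph{$g$-equivalent} if $\Ad\rho_g^\tau$ and $\Ad\rho_g^{\tau'}$ are isomorphic on some open subgroup.

\begin{lemma}\label{bound}
\begin{enumerate}
\item The space of Tate classes in $H[g]$ has dimension at most $\prod_Jc(\#J)$, where $J$ runs over the $g$-equivalence classes and $c(j)$ is the dimension of the $\SL_2$-invariants in the $j$-th tensor power of the standard representation. In particular, $c(1)=0$, $c(2)=1$ and $c(4)=2$.
\item If $\tau$ and $\tau'$ are $g$-equivalent, then $\Ad\rho_g^\tau\simeq\Ad\rho_g^{\tau'}$ on $G_{\widetilde E}$.
\item Let $\gamma$ be an automorphism of $E$ which fixes $\rb|_{G_E}$ up to isomorphism. If $\tau$ and $\tau\gamma$ are $g$-equivalent, then $g^\gamma=g$.
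\end{enumerate}
\end{lemma}

\begin{proof}
A proper algebraic subgroup of $\PGL_2$ in characteristic zero is solvable or isomorphic to $A_5$. By (H1) and $p\geq7$, the projective image of $\rho_g$ is therefore Zariski dense. By Goursat's lemma, the Zariski closure of the image of any small open subgroup under $\prod_\tau\rho_g^\tau$ contains a product of copies of $\SL_2$. There is one copy for each class $J$, acting through the standard representation on the factors indexed by $J$. Semisimplification cannot decrease the dimension of the invariants, so (1) follows.

The adjoint representations are irreducible on every open subgroup. If two of them agree on an open subgroup, they differ by a character $\xi$ on any group on which both are defined. Determinants give $\xi^3=1$ and self-duality gives $\xi^2=1$. So $\xi=1$, which proves (2).

In (3), the same argument gives $\Ad\rho_g^\gamma\simeq\Ad\rho_g$ on $G_E$. Hence $\rho_g^\gamma\simeq\rho_g\otimes\xi'$, and $\xi'^2=1$ by taking determinants. Reducing modulo $\varpi$ and using (H1), we get $\xi'=1$.
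\end{proof}

\subsection{Quadratic extensions}

\begin{theorem}\label{tate}
Assume \textup{(H1)--(H4)}. Then $\Tate(H)=\TT_Ez$, and this module is free of rank one over $\TT_F$.
\end{theorem}

\begin{proof}
Let $g$ be an eigenform of $\TT_E$. By (H4) and Lemma \ref{bound}(2), two $g$-equivalent embeddings agree on $F$. So every class has at most two elements. By parts (1) and (3) of the lemma, the Tate classes in $H[g]$ form a space of dimension at most one, which is zero unless $g^\s=g$. Lemma \ref{descent} then gives $\rank\Tate(H)\leq\rank\TT_F$.

The module $\TT_Ez$ consists of $\OO$-linear combinations of classes of Hecke translates of $Z$, so it lies in $\Tate(H)$. By Theorem \ref{primitivity}, its image in $H/\varpi$ is isomorphic to $\TT_F/\varpi$. The theorem follows.
\end{proof}

\subsection{Biquadratic fields}
We place ourselves in the setting of Theorem \ref{B}. Write $\Gamma=\Gal(E/\Q)=\{1,\s_1,\s_2,\s_3\}$, and let $F_i$ be the fixed field of $\s_i$. The base change of $f_0$ to $F_i$ satisfies (H1)--(H3), so Theorem \ref{primitivity} applies to each class $z_i$.

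\begin{theorem}\label{biquadratic}
Under the hypotheses of Theorem \ref{B}, we have $\Tate(H)=\TT_Ez_1+\TT_Ez_2+\TT_Ez_3$.
\end{theorem}

\begin{proof}
Put $r_i=\rank\TT_{F_i}$ and $r_0=\rank\TT_\Q$. We identify the embeddings of $E$ with $\Gamma$. By Lemma \ref{bound}(3), the $g$-equivalence classes are the cosets of the stabilizer of $g$ in $\Gamma$. So the Tate classes in $H[g]$ have dimension at most $0$, $1$ or $2$, according as this stabilizer has order $1$, $2$ or $4$. By Lemma \ref{descent},
$$
\rank\Tate(H)\leq\sum_{i=1}^3(r_i-r_0)+2r_0=r_1+r_2+r_3-r_0.
$$
Put $A_i=\TT_{F_i}/\varpi$. It suffices to show that the kernel of
$$
A_1\oplus A_2\oplus A_3\longrightarrow H/\varpi,\qquad(a_1,a_2,a_3)\longmapsto a_1z_1+a_2z_2+a_3z_3
$$
has dimension at most $r_0$.

Let $\e_j:\Gamma\to\{\pm1\}$ be the character with kernel $\{1,\s_j\}$, viewed as a family of signs. It is balanced for $E/F_i$ exactly when $i\neq j$. In particular $z_j^{\e_j}=0$ by Lemma \ref{support}. An element of the kernel therefore satisfies, in $H/\varpi$,
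$$
a_1z_1^{\e_3}+a_2z_2^{\e_3}=0\qquad\text{and}\qquad a_1z_1^{\e_2}+a_3z_3^{\e_2}=0.
$$
By Theorem \ref{primitivity}, these relations show that $a_1$ determines $a_2$ and $a_3$. The ideal $I_{F_2}$ kills $z_2$, so by the first relation it kills $a_1z_1^{\e_3}$. Using Theorem \ref{primitivity} again, we get $I_{F_2}a_1=0$. The kernel thus embeds in the annihilator of $I_{F_2}$ in $A_1$. Since $A_1$ is Gorenstein, this annihilator has the same dimension as
$$
A_1/I_{F_2}A_1=\TT_E/(\varpi,I_{F_1},I_{F_2})=\TT_\Q/\varpi,
$$
where the last equality is Lemma \ref{descent}. This dimension is $r_0$.
\end{proof}

\begin{thebibliography}{HLR86}

\bibitem[As77]{As77} T. Asai, \emph{On certain Dirichlet series associated with Hilbert modular forms and Rankin's method}, Math. Ann. 226 (1977).

\bibitem[AH62]{AH62} M. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology 1 (1962).

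\bibitem[BL84]{BL84} J.-L. Brylinski and J.-P. Labesse, \emph{Cohomologie d'intersection et fonctions $L$ de certaines vari\'et\'es de Shimura}, Ann. Sci. \'Ec. Norm. Sup\'er. 17 (1984).

\bibitem[CST14]{CST14} L. Cai, J. Shu and Y. Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory 8 (2014).

\bibitem[CT23]{CT23} A. Caraiani and M. Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, Compos. Math. 159 (2023).

\bibitem[CH18]{CH18} M. Chida and M.-L. Hsieh, \emph{Special values of anticyclotomic $L$-functions for modular forms}, J. reine angew. Math. 741 (2018).

\bibitem[CV05]{CV05} C. Cornut and V. Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005).

\bibitem[DDT]{DDT} H. Darmon, F. Diamond and R. Taylor, \emph{Fermat's Last Theorem}, Current Developments in Mathematics 1995, International Press.

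\bibitem[Dia97]{Dia97} F. Diamond, \emph{The Taylor--Wiles construction and multiplicity one}, Invent. Math. 128 (1997).

\bibitem[Dim09]{Dim09} M. Dimitrov, \emph{On Ihara's lemma for Hilbert modular varieties}, Compos. Math. 145 (2009).

\bibitem[Fl88]{Fl88} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).

\bibitem[Fu06]{Fu06} K. Fujiwara, \emph{Deformation rings and Hecke algebras in the totally real case}, arXiv:math/0602606.

\bibitem[GH14]{GH14} J. Getz and H. Hahn, \emph{Algebraic cycles and Tate classes on Hilbert modular varieties}, Int. J. Number Theory 10 (2014).

\bibitem[HLR86]{HLR86} G. Harder, R. Langlands and M. Rapoport, \emph{Algebraische Zyklen auf Hilbert--Blumenthal-Fl\"achen}, J. reine angew. Math. 366 (1986).

\bibitem[Hi99]{Hi99} H. Hida, \emph{Non-critical values of adjoint $L$-functions for $\SL(2)$}, Proc. Sympos. Pure Math. 66, Part 1 (1999).

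\bibitem[HZ76]{HZ76} F. Hirzebruch and D. Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. 36 (1976).

\bibitem[Hu17]{Hu17} P.-C. Hung, \emph{On the non-vanishing mod $\ell$ of central $L$-values with anticyclotomic twists for Hilbert modular forms}, J. Number Theory 173 (2017).

\bibitem[Ki09]{Ki09} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Kl87]{Kl87} C. Klingenberg, \emph{Die Tate-Vermutungen f\"ur Hilbert--Blumenthal-Fl\"achen}, Invent. Math. 89 (1987).

\bibitem[Li16]{Li16} Y. Liu, \emph{Hirzebruch--Zagier cycles and twisted triple product Selmer groups}, Invent. Math. 205 (2016).

\bibitem[LX25]{LX25} Q. Lv and B. Xie, \emph{Comparison of canonical periods under base change}, arXiv:2512.08599.

\bibitem[MR87]{MR87} V. K. Murty and D. Ramakrishnan, \emph{Period relations and the Tate conjecture for Hilbert modular surfaces}, Invent. Math. 89 (1987).

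\bibitem[Ne18]{Ne18} J. Nekov\'a\v{r}, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[Ra04]{Ra04} D. Ramakrishnan, \emph{Algebraic cycles on Hilbert modular fourfolds and poles of $L$-functions}, in Algebraic Groups and Arithmetic, Tata Inst. Fund. Res. (2004).

\bibitem[TU22]{TU22} J. Tilouine and E. Urban, \emph{Integral period relations and congruences}, Algebra Number Theory 16 (2022).

\bibitem[Va03]{Va03} V. Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. 116 (2003).

\end{thebibliography}

\end{document}
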